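# Mirror Sampling at the Cost of Mirror Descent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mirror descent minimizes a function $f$ that is $m$-strongly convex and $M$-smooth relative to an entropy $\phi$ in about $M/m$ steps, whatever the dimension. The known guarantees for its sampling counterparts lose a power of the dimension. We remove this loss when $\phi$ is a quadratic form plus a weighted logarithmic barrier of an arbitrary polyhedron, and the relative smoothness bound persists on a complex neighborhood of each point. Starting from a single point, we sample from $e^{-f}$ to high accuracy in total variation. The number of gradient evaluations, and of convex programs of the same kind as a mirror step, is $M/m$ times a polylogarithmic factor. In particular, posteriors of Poisson inverse problems with Gamma priors of shape at least two can be sampled with polylogarithmically many such programs. Bayesian logistic regression can be sampled at the cost of gradient descent, with no incoherence assumption. The proof shows that stationarity forces Hamiltonian trajectories to be close to polynomials of low degree, and that mirror descent on a Cramér transform locates the bulk of a measure from very few samples.

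**Keywords.** *Mirror Langevin, proximal sampler, logarithmic barrier, relative smoothness, Hamiltonian Monte Carlo, Cramér transform.*

## 1. Introduction

### 1.1. Problem and setting

Let $d\pi\propto e^{-f(x)}dx$ be a probability measure on an open convex set $\mathcal X\subset\mathbb R^p$. Suppose that $mD^2\phi\preceq D^2f\preceq MD^2\phi$ for a known entropy $\phi$. Then mirror descent minimizes $f$ in $O((M/m)\log(1/\varepsilon))$ steps [BBT17, LFN18]. Zhang, Peyré, Fadili and Pereyra [ZPFP20] began the non-asymptotic study of the corresponding sampling scheme. The question behind this line of work is whether the geometry of $\phi$ makes sampling as cheap as it makes optimization.

We study this question for the entropies

$$
\phi(x)=\frac12\sum_{i\in I_0}\langle a_i,x\rangle^2-\sum_{i\in I_1}w_i\log\big(\langle a_i,x\rangle-b_i\big),\qquad \mathcal X=\{x:\langle a_i,x\rangle>b_i\ \ \forall i\in I_1\},\tag{1}
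$$

where $I_0,I_1$ partition $\{1,\dots,n\}$. The class contains the energy, Burg's entropy and the logarithmic barrier of every polytope.

**Discrete scheme.** We use the log-Laplace proximal sampler [GLL+23, GST26, GSTY26]. Given $X_k$ and a step-size $h$, draw independent $\xi_i\sim\mathcal N(0,1)$ and $\gamma_i\sim\mathrm{Gamma}(w_i/h,1)$, and set

$$
\begin{aligned}
Y_k&=\sum_{i\in I_0}\big(\langle a_i,X_k\rangle+\sqrt h\,\xi_i\big)a_i-\sum_{i\in I_1}\frac{h\gamma_i}{\langle a_i,X_k\rangle-b_i}\,a_i,\\
X_{k+1}&\sim\ \text{density}\propto\exp\Big(-f(x)-\frac{\phi(x)-\langle Y_k,x\rangle}{h}\Big).
\end{aligned}\tag{2}
$$

The forward variable $Y_k$ has conditional mean $\nabla\phi(X_k)$ and covariance $hD^2\phi(X_k)$, so its noise has the same shape as that of mirror Langevin. The chain leaves $\pi$ invariant for every $h$.

**The backward step.** A nearly dimension-free bound requires $1/h$ to be polylogarithmic in $p$. The second line of (2), the *backward step*, then raises two difficulties. Its law can be far from every Gaussian in total variation, so rejection sampling fails. Its mass can also lie where $D^2\phi$ is very different from its value at the mode, so optimization alone does not supply a preconditioner.

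### 1.2. Previous work

**Mirror Langevin algorithms.** Mirror maps were used for sampling in [HKRC18]. The scheme of [ZPFP20] contracts to a Wasserstein ball of radius $O(\sqrt p)$, and [LTVW22] proved that its bias vanishes with the step-size. The underlying diffusion has a dimension-free rate [CLL+20]. Other discretizations use exact mirror Brownian motion [AC21, CCRZ26] or a Metropolis filter [SWW24]. These works allow more general entropies than (1), and all their iteration bounds are polynomial in $p$.

**Euclidean sampling.** For $I\preceq D^2f\preceq2I$, it was shown in [Ope26] that $p^{o(1)}$ queries suffice, with unrestricted computation between queries. Zhou and Suzuki [ZS26] proved that polylogarithmically many queries do not suffice at constant condition number. Some additional regularity is therefore necessary for our goal.

The closest positive result is due to Lee, Song and Vempala [LSV18]. They asked which potentials avoid a polynomial dependence on $p$, and whether the logistic loss does. For analytic losses with data matrix $H$, their cost involves the incoherence parameter $\|HH^{T}\|_{\infty\to\infty}$. This can exceed the spectral norm by a factor of order the square root of the number of data points. We borrow their collocation integrator and their use of majorants.

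**Relation to [GSTY26].** The proximal sampler of [LST21] was extended to log-Laplace transforms in [GLL+23], and its $\chi^2$ rate was found in [GST26]. Gu, Shi, Tian and Yang [GSTY26] applied it with the logarithmic barrier and sampled the uniform law on a polytope in $\widetilde O(n)$ iterations. They show that the backward law concentrates in a box of relative slacks. For $1/h\gtrsim\sqrt p$, up to logarithms, this box can be centered at the mode. For logarithmic $1/h$ they use a Metropolized random walk, with warm starts supplied by cooling. We use the same chain and the same kind of box. Our implementation of the backward step is different, and it needs no warm start.

### 1.3. Contributions

Theorem 1 gives a sampler of cost $(M/m)\,\mathrm{polylog}$ from a deterministic starting point. To our knowledge, it is the first polylogarithmic dimension bound for sampling in a barrier geometry. In the Euclidean case it removes the incoherence parameter of [LSV18].

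There are two new ingredients. Proposition 5 bounds high time derivatives of a stationary Hamiltonian trajectory: these derivatives have mean zero, and an induction shows that they concentrate. Proposition 8 locates the mean of a backward law, in the sup norm of relative slacks, from polylogarithmically many samples of its tilts.

Section 2 states the results and Section 3 proves them. The appendices contain the auxiliary estimates and the verification of the examples.

**Notations.** The letters $C,c$ denote positive universal constants, and $\widetilde O$ hides polylogarithmic factors. For a convex function $F$, we write $D_F(x,x')=F(x)-F(x')-\langle\nabla F(x'),x-x'\rangle$ and $J_F(x,x')=D_F(x,x')+D_F(x',x)$. The Euclidean projection onto a closed convex set $B$ is $\Pi_B$.

## 2. Main contributions

### 2.1. Assumptions on $\phi$ and $f$

Throughout, $e^{-f}$ is integrable on the nonempty set $\mathcal X$.

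**The entropy.**

> **(A1)** $\phi$ has the form (1), the $a_i$ span $\mathbb R^p$, and $w_i\ge1$.

Put $s_i=1$ for $i\in I_0$ and $s_i(x)=(\langle a_i,x\rangle-b_i)/\sqrt{w_i}$ for $i\in I_1$. Then $D^2\phi=\sum_ia_ia_i^T/s_i^2$. For $u\in\mathbb C^p$, define

$$
\|u\|_x^2=\sum_i\frac{|a_i^Tu|^2}{s_i(x)^2},\qquad \|u\|_{x,\infty}=\max_i\frac{|a_i^Tu|}{s_i(x)}.
$$

**Relative strong convexity.**

> **(A2)** $D^2f\succeq mD^2\phi$ on $\mathcal X$, for some $m>0$.

It follows that $f$ has a unique minimizer $x_\star\in\mathcal X$.

**Analytic relative smoothness.**

> **(A3)** There is $M\ge4$ such that, for every $x\in\mathcal X$, the function $f$ extends holomorphically to $\{\zeta\in\mathbb C^p:\|\zeta-x\|_{x,\infty}<M^{-1/2}\}$, and on this set $|u^TD^2f(\zeta)v|\le M\|u\|_x\|v\|_x$ for all $u,v\in\mathbb C^p$.

At $\zeta=x$ this is ordinary relative smoothness. We make no assumption on the conditioning or coherence of the $a_i$, or on the commutator of the two Hessians.

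### 2.2. Cost model

We work with real arithmetic and can draw scalar Gaussian and Gamma variables. A *separable program* is a problem

$$
\min_x\ \langle\theta,x\rangle+\sum_{i=1}^n\varphi_i(\langle a_i,x\rangle),
$$

where each $\varphi_i$ is a convex quadratic or a function $-w\log(t-b)$ with $w>0$, possibly restricted to an interval. One step of mirror descent is such a program. So is a linear system with matrix $D^2\phi(z)$. For Burg's entropy a separable program takes $O(p)$ operations.

The *cost* of an algorithm is its number of evaluations of $\nabla f$ and of separable programs. For each unit of cost, our algorithm also does polylogarithmically many vector operations and products with the matrix $(a_i)$ or its transpose.

### 2.3. Statement of the main result

**Theorem 1.** *Assume (A1)–(A3). Let $x_0\in\mathcal X$, $\varepsilon\in(0,1)$ and*

$$
N\ge n+M+\frac1m+\frac1\varepsilon+J_\phi(x_0,x_\star).
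$$

*Given $x_0,m,M,N$, one can generate a point whose law is within total variation distance $\varepsilon$ of $\pi$, at cost at most*

$$
C\,\frac Mm\,\log^{36}N .
$$

*If $I_1=\emptyset$, the only programs used are linear systems with the constant matrix $D^2\phi$.*

Up to logarithms, this is the cost of mirror descent. We have not optimized the constant or the exponent. Some dependence on $p$ is necessary already for Gaussian targets [CDL+23]. By [ZS26], the theorem becomes false if (A3) is replaced by ordinary relative smoothness.

From a warm start, (A2) can be replaced by a spectral gap for the mirror Langevin diffusion.

**Corollary 2.** *Assume (A1) and (A3), with $f$ convex. Suppose that, for some $0<m\le M$ and all smooth $F$,*

$$
m\operatorname{Var}_\pi F\le\mathbb E_\pi\langle(D^2\phi)^{-1}\nabla F,\nabla F\rangle .
$$

*Let $N\ge n+M+1/m+1/\varepsilon$. Given a random starting point with law at most $N\pi$, one can sample within total variation distance $\varepsilon$ of $\pi$ at cost $C(M/m)\log^{32}N$.*

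### 2.4. Examples

The constants below are checked in Appendix D. In the first row, $Q$ is a convex quadratic polynomial and $\alpha_i>0$. In the other two, $H$ is a nonzero matrix with rows $H_j$, and $s=\|H\|_2^2$.

| Density proportional to | Entropy $\phi$ | $m$ | $M$ |
|---|---|---|---|
| $e^{-Q(x)}\prod_i(\langle a_i,x\rangle-b_i)^{\alpha_i}$ | (1), with the quadratic part of $Q$ and $w_i=\max(1,\alpha_i)$ | $\min(1,\min_i\alpha_i)$ | $4$ |
| $e^{-\lVert x\rVert_2^2/2}\prod_j(1+e^{-\langle H_j,x\rangle})^{-1}$ | $\lVert x\rVert_2^2/2+\lVert Hx\rVert_2^2/(2s)$ | $1/2$ | $4+s$ |
| $\det(H^T\mathrm{diag}(x)H)\prod_ix_i^{\alpha}e^{-x_i}$, with $H$ of full column rank | $-\sum_i\log x_i$ | $\alpha$ | $4+4\alpha$ |

1. The first row contains the Gamma and Beta examples of [ZPFP20]. It also contains the posterior of a Poisson linear inverse problem, with an arbitrary nonnegative forward operator and Gamma priors of shape greater than one. When all $\alpha_i\ge1$, sampling reduces to polylogarithmically many separable programs. With the solver of [LSZ19] and Remark 10, this takes $\widetilde O(n^{2.38})$ expected operations on any polyhedron.

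2. In the second row $I\preceq D^2\phi\preceq2I$, so conjugate gradients solve the linear systems quickly. Bayesian logistic regression is thus sampled in time $\widetilde O\big((1+\|H\|_2^2)(\mathrm{nnz}(H)+p)\big)$ for every data matrix.

## 3. Proof of the Main Result

### 3.1. Parameters and backward laws

We may assume that $N$ exceeds a large universal constant. Set

$$
L=\lceil\log N\rceil,\quad K=L^2,\quad \ell=L^5,\quad R=L^8,\quad h=\frac1{ML^{24}},\quad T=\Big\lceil\frac K{mh}\Big\rceil\le N^3 .
$$

A quantity is *polynomial* if it is at most $N^C$, and *negligible* if it is at most $e^{-cK}$. The product of a polynomial and a negligible quantity is negligible. An event holds *w.h.p.* if its complement has negligible probability.

We rescale by $h$. Let $\psi=\phi/h$, $D=D_\psi$, $J=J_\psi$ and $\sigma_i=\sqrt h\,s_i$. Write $|u|_x=\|u\|_x/\sqrt h$ and $|u|_{x,\infty}=\|u\|_{x,\infty}/\sqrt h$, and define the box

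$$
B_z(r)=\{x\in\mathbb R^p:|x-z|_{z,\infty}\le r\}.
$$

Each $\sigma_i$ is affine, with $\nabla\sigma_i=\lambda_ia_i$ and $0\le\lambda_i\le L^{-12}$. Hence

$$
|\sigma_i(x)/\sigma_i(z)-1|\le rL^{-12}\qquad\text{for }x\in B_z(r).\tag{3}
$$

In particular $B_z(20LR)\subset\mathcal X$, and the local norms at any two points of this box agree within a factor $1.01$. A direct computation also gives

$$
\langle\nabla\psi(x')-\nabla\psi(x),u\rangle=\sum_i\frac{\langle a_i,x'-x\rangle\langle a_i,u\rangle}{\sigma_i(x)\sigma_i(x')}.\tag{4}
$$

Fix a value $Y$ of the forward variable and let $V=f+\psi-\langle Y/h,\cdot\rangle$. Let $\Theta$ be the set of $\theta$ for which $\nu_\theta\propto e^{-V+\langle\theta,\cdot\rangle}$ can be normalized. The backward law is $\nu_0$. Denote the mean of $\nu_\theta$ by $\bar x(\theta)$, and put $\bar x=\bar x(0)$.

The Cramér transform $\Gamma$ is the convex conjugate of $\theta\mapsto\log\int e^{\langle\theta,x\rangle}d\nu_0$. It is nonnegative and vanishes at $\bar x$. Integrable log-concave functions decay exponentially, so $\Theta$ is open. By the theory of regular exponential families [BN78, Chapter 9], $\nabla\Gamma:\mathcal X\to\Theta$ is the inverse of the mean map, and $D^2\Gamma(\bar x(\theta))=\operatorname{Cov}(\nu_\theta)^{-1}$.

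The next two statements are proved in Appendices B and C.

**Lemma 3.** *Let $\theta\in\Theta$, $X\sim\nu_\theta$ and $x=\bar x(\theta)$. Then*

$$
\mathbb P(|X-x|_{x,\infty}>\ell)\le e^{-2L^4},\qquad \mathbb E\big[(\nabla V(X)-\theta)^{\otimes2}\big]\preceq2D^2\psi(x).
$$

*Moreover, $\frac12D^2\psi\preceq D^2\Gamma\preceq2D^2\psi$ on $\mathcal X$.*

**Lemma 4.** *Run the exact chain (2) from $x_0$. Then $\mathrm{KL}(\mathrm{Law}(X_T)\,\|\,\pi)$ is negligible. For each $k<T$, with probability at least $1-N^{-6}$, the mean $\bar x$ of the backward law given $Y_k$ is such that $J(X_k,\bar x)$ is polynomial.*

It remains to implement the backward step.

### 3.2. Regularity of stationary trajectories

Fix $z\in\mathcal X$. We use *local coordinates at $z$*, meaning affine coordinates in which $z=0$ and $D^2\psi(z)=I$, and we drop the index $z$. Then $|\cdot|$ is the Euclidean norm and $|u|_\infty\le|u|\le\sqrt n\,|u|_\infty$. Write

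$$
V(x)=\tfrac12x^Tx+g(x).
$$

Let $B^{\mathbb C}(r)=\{\zeta\in\mathbb C^p:|\zeta|_\infty\le r\}$. On $B^{\mathbb C}(7R)$, the formula $D^2\psi=\sum_ia_ia_i^T/\sigma_i^2$ gives $\|D^2\psi-I\|\le21L^{-4}$, and (A3) gives $\|D^2f\|\le L^{-24}$. So $g$ is holomorphic there, with $\|D^2g\|\le L^{-3}$. The field

$$
G=\nabla g\circ\Pi_{B^{\mathbb C}(6R)}
$$

is therefore $L^{-3}$-Lipschitz on $\mathbb C^p$, and $|G-G(0)|\le N$. It commutes with complex conjugation and equals $\nabla g\circ\Pi_{B(6R)}$ on $\mathbb R^p$.

Let $t_*=\arccos0<1.6$ be a quarter period of the harmonic oscillator.

**Proposition 5.** *Let $\theta\in\Theta$ satisfy $\bar x(\theta)\in B(4R)$. Let $x(t)$ solve*

$$
\ddot x=\theta-x-\nabla g(x),\qquad (x(0),\dot x(0))\sim\nu_\theta\otimes\mathcal N(0,I).\tag{5}
$$

*Then w.h.p. $x(t)\in B(5R)$ on $[0,t_*]$, and $F(t)=\nabla g(x(t))$ is within negligible uniform distance on $[0,t_*]$ of a polynomial of degree less than $K$.*

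*Proof.* The energy has compact sublevel sets in $\mathcal X\times\mathbb R^p$. Hence the flow exists for all times and preserves its initial law. Define

$$
\Omega_0=B(4.5R)\times\{|v|\le N/2\},\qquad \Omega=B(5R)\times\{|v|\le N\}.
$$

By Lemma 3, $\mathbb P(\Omega_0^c)\le2e^{-2L^4}$. Let $\mathbb P_\Omega$ be the law conditioned on $\Omega$. It is $\frac12$-strongly log-concave.

Let $c_j(x,v)$ be the $j$-th Taylor coefficient at time zero of the trajectory from $(x,v)$, and put $P_j(\tau)=\sum_{l\le j}c_l\tau^l$. Then $c_0=x$ and $c_1=v$. By (5), $(j+1)(j+2)c_{j+2}$ is the coefficient of $\tau^j$ in $\theta-P_j(\tau)-\nabla g(P_j(\tau))$.

*1. Crude bounds.* By Lemma 3, $|\nabla V-\theta|\le2\sqrt p$ at some point of $B(5R)$. This field is $2$-Lipschitz on $B^{\mathbb C}(6R)$, a set of diameter at most $12R\sqrt n$. Thus

$$
|\nabla V-\theta|\le N\quad\text{on }B^{\mathbb C}(6R).\tag{6}
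$$

By Picard iteration, a trajectory from $\Omega$ extends to complex times $|\tau|\le1/N$, and its position moves by at most $2$. Cauchy's estimates give, on $\Omega$,

$$
|c_j|\le N^{j+1}\quad(j\ge0),\qquad |F^{(K)}(0)|/K!\le N^{K+1}.\tag{7}
$$

*2. The coefficients are almost centered.* The generator $\mathcal L$ of the flow is antisymmetric, and $\mathcal Lc_{j-1}=jc_j$. The cutoff $\chi=(1-\operatorname{dist}(\cdot,\Omega_0))_+$ is supported in $\Omega$, and

$$
j\,\mathbb E[\chi c_j]=-\mathbb E[c_{j-1}\mathcal L\chi].
$$

Almost everywhere, $|\mathcal L\chi|\le2N$, and both $\mathcal L\chi$ and $\mathbf 1_\Omega-\chi$ vanish outside $\Omega\setminus\Omega_0$. Since $N^{K+1}\le e^{L^3+L}$, (7) gives

$$
|\mathbb E_\Omega c_j|\le12N^{K+1}e^{-2L^4}\le e^{-L^4}\qquad(1\le j\le K).\tag{8}
$$

*3. Lipschitz substitutes.* Define $\tilde c_0=x$, $\tilde c_1=v$, $\tilde P_j(\tau)=\sum_{l\le j}\tilde c_l\tau^l$, and

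$$
(j+1)(j+2)\,\tilde c_{j+2}=\operatorname*{Avg}_{|\tau|=5}\ \tau^{-j}\Big(\theta-\tilde P_j(\tau)-G(\tilde P_j(\tau))\Big),
$$

where the average is uniform on the circle. These functions take values in $\mathbb R^p$ and are globally Lipschitz in $(x,v)$. Let $\Lambda_j$ be their Lipschitz constants, and let $A_j=\sum_{l\le j}5^l\Lambda_l$. The definition gives $5^{j+2}\Lambda_{j+2}\le50A_j/((j+1)(j+2))$. Hence

$$
A_j\le6\prod_{l\ge0}\Big(1+\frac{50}{(l+1)(l+2)}\Big)\le C .
$$

Let $\mathcal E\subset\Omega$ be the event that $|\tilde c_j-\mathbb E_\Omega\tilde c_j|_\infty\le\ell\Lambda_j$ for all $j\le K$. Gaussian concentration for strongly log-concave measures gives

$$
\mathbb P_\Omega(\mathcal E^c)\le2n(K+1)e^{-\ell^2/4}\le e^{-2L^4}.
$$

*4. The substitutes are exact on $\mathcal E$.* Let $1\le j\le K$, and suppose that $\tilde c_l=c_l$ on $\mathcal E$ for all $l\le j$. This holds for $j=1$. By (7) and the Lipschitz bound, $|\tilde c_l|\le2N^{K+1}$ on all of $\Omega$. With (8), we get $|\mathbb E_\Omega\tilde c_l|\le2e^{-L^4}$ for $1\le l\le j$. Therefore, on $\mathcal E$,

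$$
\sum_{l=1}^j5^l|c_l|_\infty\le C\ell+2K5^Ke^{-L^4}<R.\tag{9}
$$

So $P_{j-1}$ and $P_j$ map the disc $|\tau|\le5$ into the interior of $B^{\mathbb C}(6R)$, where $G=\nabla g$ is holomorphic. Cauchy's formula gives $\tilde c_{j+1}=c_{j+1}$ on $\mathcal E$. By induction, (9) holds for $j=K$.

*5. The remainder.* The vector $F^{(K)}(0)/K!$ is the coefficient of $\tau^K$ in $\nabla g(P_K(\tau))$. On $\mathcal E$ its norm is at most $N5^{-K}$. Using (7) on $\Omega\setminus\mathcal E$, and then stationarity, we obtain for every $t$

$$
\mathbb E\big[\mathbf 1_\Omega(x(t),\dot x(t))\,|F^{(K)}(t)|/K!\big]\le2N5^{-K}.
$$

W.h.p. the trajectory lies in $\Omega_0$ at every multiple of $1/N$ in $[0,t_*]$. Its speed in $\Omega$ is at most $2N$, so it then stays in $\Omega$ throughout. The Taylor polynomial of degree $K-1$ approximates $F$ within

$$
Kt_*^{K-1}\int_0^{t_*}\frac{|F^{(K)}(t)|}{K!}\,dt .
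$$

The expectation of this quantity, restricted to the preceding event, is at most $2KN(t_*/5)^K\le2KNe^{-K}$. Markov's inequality finishes the proof. ∎

### 3.3. A local sampler

We keep local coordinates at $z$. Let $t_1,\dots,t_K$ be the Chebyshev nodes of $[0,t_*]$, with Lagrange polynomials $l_j$. Their Lebesgue constant $\sup_t\sum_j|l_j(t)|$ is at most $K$.

Given $x,v,\theta\in\mathbb R^p$ and an array $\mathbf F=(F_1,\dots,F_K)$ of vectors, put

$$
x_{\mathbf F}(t)=x\cos t+v\sin t+\theta(1-\cos t)-\int_0^t\sin(t-t')\sum_jl_j(t')F_j\,dt'.\tag{10}
$$

This is Duhamel's formula for (5), with $\nabla g(x(t'))$ replaced by an interpolant. Start from $F_j=G(0)$, and apply $K$ times the simultaneous update $F_j\leftarrow G(x_{\mathbf F}(t_j))$. Let $\Phi(x,v,\theta)$ be the final value of $x_{\mathbf F}(t_*)$.

The *local sampler* draws independent $v_1,\dots,v_K\sim\mathcal N(0,I)$, sets $S_0=0$ and $S_k=\Phi(S_{k-1},v_k,\theta)$, and returns $S(\theta)=S_K$. Its cost is $O(K^3)$. Write $\tilde x(\theta)=\mathbb ES(\theta)$.

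**Proposition 6.**

1. *The map $\theta\mapsto\tilde x(\theta)-\theta$ is $\frac1{10}$-Lipschitz on $\mathbb R^p$.*
2. *For every $\theta$, w.h.p. $|S(\theta)-\tilde x(\theta)|_\infty\le\ell/2$.*
3. *If $\theta\in\Theta$ and $\bar x(\theta)\in B(4R)$, then $S(\theta)$ can be coupled with $X\sim\nu_\theta$ so that w.h.p. $|S(\theta)-X|$ is negligible. Also, $|\tilde x(\theta)-\bar x(\theta)|$ is negligible.*
4. *If $\tilde x(\theta)\in B(3R)$, then $\theta\in\Theta$ and $|\tilde x(\theta)-\bar x(\theta)|$ is negligible.*

*Proof.* The integral in (10) is $K$-Lipschitz in $\mathbf F$ for the norm $\max_j|F_j|$. The update is therefore a contraction with factor $KL^{-3}=1/L$. By induction, every iterate $\mathbf F$ is $2L^{-3}$-Lipschitz in $(x,v,\theta)$ for the sum of the three norms. Thus $\Phi-v-\theta$ is $(2/L)$-Lipschitz.

Iterating over $k$, we find that $S(\theta)-\theta$ is $(6/L)$-Lipschitz in $\theta$, and that $S(\theta)$ is $2$-Lipschitz in $(v_1,\dots,v_K)$ for the Euclidean norm. The first fact gives (1). The second gives (2), by Gaussian concentration.

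For (3), consider one stationary trajectory on the event of Proposition 5, and set $F_j^*=F(t_j)=G(x(t_j))$. The interpolation error of $F$ is negligible, so $x_{\mathbf F^*}$ is uniformly within negligible distance of the trajectory. Hence $\mathbf F^*$ is a fixed point of the update up to a negligible error. The initial array is within $N$ of $\mathbf F^*$. After $K$ contractions, $|\Phi(x(0),\dot x(0),\theta)-x(t_*)|$ is negligible.

Now run exact Hamiltonian Monte Carlo $(Z_k)$ from $Z_0\sim\nu_\theta$, with integration time $t_*$ and the same velocities $v_k$. Each of its trajectories is stationary. So w.h.p. $|Z_0|\le N$ and, for all $k\le K$,

$$
|S_k-Z_k|\le\frac2L|S_{k-1}-Z_{k-1}|+\text{negligible}.
$$

Take $X=Z_K$. By (6) and (10), $|S(\theta)|\le|v_K|+(K+1)N$. Both $S(\theta)$ and $X$ thus have polynomial second moments, and the Cauchy–Schwarz inequality gives the claim on the means.

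For (4), put $x=\tilde x(\theta)$ and $\theta'=\nabla\Gamma(x)$. By (3), $|\tilde x(\theta')-\tilde x(\theta)|$ is negligible. By (1), so is $|\theta'-\theta|$. The function $\Gamma-\langle\theta,\cdot\rangle$ is $\frac14$-strongly convex on the unit ball around $x$, and its gradient at $x$ is negligible. It therefore has a critical point at negligible distance from $x$. That point is $\bar x(\theta)$. ∎

### 3.4. Locating the mean

To sample $\nu_0$ we need a center $z$ with $\bar x\in B_z(4R)$. We find one by minimizing $\Gamma$. A single sample estimates a mean with Euclidean error of order $\sqrt p$, which is too large for ordinary stochastic mirror descent. Its sup-norm error is at most $\ell$, however. The next lemma uses this to obtain an error controlled by the current optimality gap.

**Lemma 7.** *Let $z\in\mathcal X$, and let $q$ minimize $\Gamma$ on $B_z(R)$. Suppose that $y\in B_z(R/2)$ and that $\gamma=1+\Gamma(y)$ is polynomial. Then*

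$$
|y-q|_z^2\le8\big(\Gamma(y)-\Gamma(q)\big).\tag{11}
$$

*Given only $z$, one can compute $\theta$ and $\hat x$ at cost $O(K^4)$ such that w.h.p. $\theta=\nabla\Gamma(x)$ for a point $x$ with*

$$
x\in B_z(4R),\qquad |x-q|_z\le\sqrt\gamma/L,\qquad |\hat x-x|_{z,\infty}\le2\ell .
$$

*Proof.* Use local coordinates at $z$. Write $B=B(R)$, $\theta_*=\nabla\Gamma(q)$ and $d=y-q$. Optimality of $q$ and $\frac14$-strong convexity on $B$ give

$$
0\le\langle\theta_*,d\rangle\le\Gamma(y)-\Gamma(q)-|d|^2/8 .
$$

This proves (11). Since $B$ contains the ball of radius $R/2$ around $y$, optimality also gives $|\theta_*|\le2\gamma/R$.

Every call to the local sampler uses fresh randomness. We work on the event that every error $e=S(\theta)-\tilde x(\theta)$ satisfies $|e|_\infty\le\ell$.

*1. Approaching $q$.* Let $\mathcal R=\Pi_B-\mathrm{Id}$, which is $1$-Lipschitz. From $\theta=0$, repeat $K$ times

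$$
\theta\leftarrow\mathcal R\big(S(\theta)-\theta\big).
$$

Put $\zeta=q-\theta_*$, so that $\Pi_B\zeta=q$. Then $\mathcal R(\zeta+e)=\theta_*+u$, where $q+u=\Pi_{B-e}\zeta$. We bound $u$.

Let $\delta=2\ell/R=2L^{-3}$. Because $y\in B(R/2)$, we have $q+\delta d\in B-e$ and $q+(1-\delta)u+\delta d\in B$. The variational inequalities of the two projections give

$$
\langle\theta_*+u,\ \delta d-u\rangle\ge0,\qquad \langle\theta_*,\ (1-\delta)u+\delta d\rangle\ge0 .
$$

The second yields $-\langle\theta_*,u\rangle\le2\delta\gamma$. The first then yields $|u|^2\le3\delta\gamma+\delta|u|\sqrt{8\gamma}$. Hence $|u|\le C\sqrt{\delta\gamma}$.

By parts 1 and 3 of Proposition 6, $|\tilde x(\theta)-\theta-\zeta|\le\frac1{10}|\theta-\theta_*|$ up to a negligible term. Each update therefore satisfies

$$
|\theta_{\rm new}-\theta_*|\le\tfrac1{10}|\theta-\theta_*|+C\sqrt{\delta\gamma}.
$$

After $K$ updates we have a tilt $\theta_0$ with $|\tilde x(\theta_0)-q|\le C\sqrt{\delta\gamma}$.

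*2. Returning to the box.* The remaining error could be concentrated on a few slacks, and so take $\tilde x(\theta_0)$ far outside the box. Put $r_j=R+2j\ell$. For $0\le j<K$, draw $S=S(\theta_j)$ and set

$$
\theta_{j+1}=\theta_j+\Pi_{B(r_j+\ell)}S-S .
$$

Let $d_j=\operatorname{dist}(\tilde x(\theta_j),B(r_j))$. Since $|e|_\infty\le\ell$, the step has length at most $d_j$, and $\tilde x(\theta_j)+\theta_{j+1}-\theta_j\in B(r_{j+1})$. Part 1 of Proposition 6 gives $d_{j+1}\le d_j/10$.

We have $d_0\le C\sqrt{\delta\gamma}$ and $r_K\le2R$. Hence $\tilde x(\theta_K)\in B(3R)$. Summing the step lengths gives $|\tilde x(\theta_K)-q|\le C\sqrt\gamma\,L^{-3/2}$. Return $\theta=\theta_K$ and $\hat x=S(\theta_K)$. Part 4 of Proposition 6 gives the conclusion, with $x=\bar x(\theta_K)$. ∎

We need two elementary inequalities, proved in Appendix A. First, let $t\ge1$ and let $x,x'\in\mathcal X$ satisfy $|\sigma_i(x)/\sigma_i(x')-1|\le2/t$ for all $i$. Then

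$$
\sum_i\frac{|\langle a_i,x'-x\rangle\langle a_i,\bar x-x\rangle|}{\sigma_i(x)\sigma_i(x')}\le tJ(x,x')+\frac{12}tD(\bar x,x).\tag{12}
$$

Second, let $x,x'\in B_z(4R)$ and $1\le t\le L$, and let $F$ be either $\Gamma$ or $D(\bar x,\cdot)$. Then

$$
F(x')\le\Big(1+\frac{12}t\Big)F(x)+4t|x'-x|_z^2.\tag{13}
$$

**Proposition 8.** *Given $z_0\in\mathcal X$ with $J(z_0,\bar x)$ polynomial, one can compute at cost $O(K^5)$ a point $z$ such that w.h.p. $\bar x\in B_z(4\ell)$.*

*Proof.* Apply Lemma 7 at $z_0$. Given the output $(\theta,\hat x)$ of the last application, solve the separable program

$$
\Delta=\operatorname{argmin}\Big\{\langle\theta,\Delta\rangle+8D(\hat x+\Delta,\hat x)\ :\ \sigma_i(\hat x+\Delta)\ge\tfrac12\sigma_i(\hat x)\ \ \forall i\Big\},\tag{14}
$$

and apply Lemma 7 again at $z^+=\hat x+\Delta$. After $K$ such rounds, return the last $\hat x$.

Let $x$ be the unknown point with $\theta=\nabla\Gamma(x)$. We track the potential

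$$
\Psi(x)=D(\bar x,x)+C_1\Gamma(x),\qquad C_1=2^{14}.
$$

*1. The mirror step.* For every feasible $\Delta$ we have $x+\Delta\in B_{\hat x+\Delta}(6\ell)$. By (3),

$$
\sigma_i(x+\Delta)/\sigma_i(\hat x+\Delta)=1+O(L^{-7}).\tag{15}
$$

Integrating Hessians gives $D(x+\Delta,x)\le2D(\hat x+\Delta,\hat x)$. Lemma 3 and $\Gamma\ge0$ then bound the objective in (14) from below by $4D(\hat x+\Delta,\hat x)-\Gamma(x)$. So the minimizer exists. For this minimizer, set

$$
y=x+\Delta,\qquad \mathbf g=\nabla\psi(y)-\nabla\psi(x),\qquad \hat{\mathbf g}=\nabla\psi(z^+)-\nabla\psi(\hat x),
$$

and put $E=J(x,y)=\langle\mathbf g,\Delta\rangle$ and $P=\Gamma(x)-\Gamma(y)$.

Optimality says that $\langle\theta+8\hat{\mathbf g},\Delta'-\Delta\rangle\ge0$ for every feasible $\Delta'$. Take $\Delta'=0$. By (4) and (15), $-\langle\theta,\Delta\rangle\ge4E$. Lemma 3 gives $P\ge-\langle\theta,\Delta\rangle-2E$, and so

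$$
P\ge-\tfrac12\langle\theta,\Delta\rangle\ge2E\ge0 .
$$

Next take $\Delta'=(\bar x-x)/4$, which is feasible because $\sigma_i(\bar x)>0$. Since $\langle\theta+8\hat{\mathbf g},\Delta\rangle\ge-2P$, we get

$$
\langle\hat{\mathbf g},\bar x-x\rangle\ge\tfrac18\langle\theta,x-\bar x\rangle-P\ge\tfrac18\Gamma(x)+\tfrac1{16}D(\bar x,x)-P .
$$

The last step uses $\langle\theta,x-\bar x\rangle=\Gamma(x)+D_\Gamma(\bar x,x)$.

By (4), (15), and (12) with $t=1$,

$$
|\langle\mathbf g-\hat{\mathbf g},\bar x-x\rangle|\le CL^{-7}\big(E+D(\bar x,x)\big).
$$

Insert these bounds in the identity $D(\bar x,y)=D(\bar x,x)+D(x,y)-\langle\mathbf g,\bar x-x\rangle$. As $D(x,y)\le E\le P/2$, we obtain

$$
D(\bar x,y)\le\tfrac{19}{20}D(\bar x,x)-\tfrac18\Gamma(x)+2P.\tag{16}
$$

*2. The box step.* We have $y\in B_{z^+}(R/2)$ and $\Gamma(y)\le\Gamma(x)$. So Lemma 7 applies at $z^+$ whenever $\Psi(x)$ is polynomial. Let $q$ and $x^+$ be the points it describes. By (11), and (13) with $t=480$,

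$$
D(\bar x,q)\le\tfrac{41}{40}D(\bar x,y)+C_1\big(\Gamma(y)-\Gamma(q)\big).\tag{17}
$$

Together with (16), this gives

$$
\Psi(q)\le\Psi(x)-\tfrac1{40}D(\bar x,x)-\tfrac18\Gamma(x).
$$

By (13) with $t=L$,

$$
\Psi(x^+)\le\Big(1+\frac{12}L\Big)\Psi(q)+\frac CL\big(1+\Gamma(y)\big).\tag{18}
$$

Hence $\Psi(x^+)\le(1-c)\Psi(x)+C/L$.

*3. Conclusion.* In the first application of Lemma 7, take $y=z_0$. Then (17) and (18) show that the first value of $\Psi$ is polynomial. The recursion keeps it polynomial, and after $K$ rounds $\Psi(x)\le1$. By (19) in Appendix A, $|\bar x-x|_x\le3$. Therefore $\bar x\in B_{\hat x}(4\ell)$. ∎

### 3.5. Proof of Theorem 1

**Lemma 9.** *Given $z$ with $\bar x\in B_z(4R)$, one can sample within total variation distance $N^{-9}$ of $\nu_0$ at cost $O(K^3)$.*

*Proof.* In local coordinates at $z$, return $S(0)+N^{-10}\xi$ with a fresh $\xi\sim\mathcal N(0,I)$. By part 3 of Proposition 6, its law is at negligible total variation distance from that of $X+N^{-10}\xi$, where $X\sim\nu_0$. By Lemma 3, a translation by $u$ changes $\nu_0$ in total variation by at most $\frac12\mathbb E|\langle\nabla V(X),u\rangle|\le|u|$. Averaging over $u=N^{-10}\xi$ proves the lemma. ∎

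Now run (2) for $T$ steps. Implement each backward step by Proposition 8 with $z_0=X_k$, followed by Lemma 9. If some operation is undefined, stop and return $x_0$.

Couple this algorithm with the exact chain until their first disagreement. By Lemma 4, Proposition 8 and Lemma 9, a disagreement has probability at most $2TN^{-6}\le2N^{-3}$. By Lemma 4 and Pinsker's inequality, the total error is at most $1/N\le\varepsilon$. The cost is $O(TK^5)=O((M/m)L^{36})$.

Finally, suppose that $I_1=\emptyset$. The local norms are then constant, and $\nabla g$ is $L^{-3}$-Lipschitz on all of $\mathbb R^p$. We omit Proposition 8, and run the local sampler with $G=\nabla g$, starting point $S_0=X_k$ and initial array $F_j=\nabla g(X_k)$.

Interpolation reproduces constants, so this algorithm does not depend on the choice of origin. We may thus analyze it with the origin at $\bar x$. The coupling in part 3 of Proposition 6 still works, because it only needs $S_0$ and the initial array to be at polynomial distance from their targets. Lemma 4 provides this. No projection is used. ∎

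**Remark 10 (Inexact programs).** It suffices to solve each program up to a negligible distance in the local norm. By the Lipschitz bounds in Proposition 6, such errors change $S(\theta)$ negligibly. They add negligible terms to the two recursions of Lemma 7. In (14) they only move the next center, and $y\in B_{z^+}(R/2)$ remains true.

On the good event, all data and solutions have polynomial size in local coordinates, and the programs are $N^{-C}$-strongly convex on that scale. Precision $e^{-L^3}$ is therefore enough. A solver with logarithmic dependence on the precision adds only a polylogarithmic factor.

## Conclusion

For quadratic and polyhedral logarithmic entropies, and potentials that are analytic in the sense of (A3), sampling costs the same as mirror descent up to logarithms. No warm start or annealing is needed.

The result has three limits. It does not cover Shannon's entropy. It does not decide whether a $p^{o(1)}$ bound holds in barrier geometry under relative smoothness alone. For the uniform law on a polytope, (A2) fails and the spectral gap in Corollary 2 can be of order $1/n$, so the worst-case bound of [GSTY26] is not improved.

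## References

- [AC21] K. Ahn, S. Chewi. Efficient constrained sampling via the mirror-Langevin algorithm. NeurIPS, 2021.
- [BN78] O. Barndorff-Nielsen. *Information and Exponential Families in Statistical Theory*. Wiley, 1978.
- [BBT17] H. Bauschke, J. Bolte, M. Teboulle. A descent lemma beyond Lipschitz gradient continuity. *Math. Oper. Res.*, 2017.
- [BL97] S. Bobkov, M. Ledoux. Poincaré's inequalities and Talagrand's concentration phenomenon for the exponential distribution. *Probab. Theory Related Fields*, 1997.
- [BL00] S. Bobkov, M. Ledoux. From Brunn–Minkowski to Brascamp–Lieb and to logarithmic Sobolev inequalities. *Geom. Funct. Anal.*, 2000.
- [BrL76] H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.*, 1976.
- [CCRZ26] F. Chen, S. Chewi, A. Rakhlin, M. Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022.
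- [CDL+23] S. Chewi, J. de Dios Pont, J. Li, C. Lu, S. Narayanan. Query lower bounds for log-concave sampling. FOCS, 2023.
- [CLL+20] S. Chewi, T. Le Gouic, C. Lu, T. Maunu, P. Rigollet, A. Stromme. Exponential ergodicity of mirror-Langevin diffusions. NeurIPS, 2020.
- [CE17] D. Cordero-Erausquin. Transport inequalities for log-concave measures, quantitative forms, and applications. *Canad. J. Math.*, 2017.
- [GLL+23] S. Gopi, Y. T. Lee, D. Liu, R. Shen, K. Tian. Algorithmic aspects of the log-Laplace transform and a non-Euclidean proximal sampler. COLT, 2023.
- [GST26] A. Gu, B. Shi, K. Tian. Functional stochastic localization. arXiv:2602.03999.
- [GSTY26] A. Gu, B. Shi, K. Tian, H. Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
- [HKRC18] Y.-P. Hsieh, A. Kavis, P. Rolland, V. Cevher. Mirrored Langevin dynamics. NeurIPS, 2018.
- [LST21] Y. T. Lee, R. Shen, K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT, 2021.
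- [LSV18] Y. T. Lee, Z. Song, S. Vempala. Algorithmic theory of ODEs and sampling from well-conditioned logconcave densities. arXiv:1812.06243.
- [LSZ19] Y. T. Lee, Z. Song, Q. Zhang. Solving empirical risk minimization in the current matrix multiplication time. COLT, 2019.
- [LTVW22] R. Li, M. Tao, S. Vempala, A. Wibisono. The mirror Langevin algorithm converges with vanishing bias. ALT, 2022.
- [LFN18] H. Lu, R. Freund, Y. Nesterov. Relatively smooth convex optimization by first-order methods, and applications. *SIAM J. Optim.*, 2018.
- [Ope26] OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math, 2026.
- [SWW24] V. Srinivasan, A. Wibisono, A. Wilson. Fast sampling from constrained spaces using the Metropolis-adjusted mirror Langevin algorithm. COLT, 2024.
- [Vil09] C. Villani. *Optimal Transport: Old and New*. Springer, 2009.
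- [ZPFP20] K. S. Zhang, G. Peyré, J. Fadili, M. Pereyra. Wasserstein control of mirror Langevin Monte Carlo. COLT, 2020.
- [ZS26] H. Zhou, T. Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813.

## Appendix A. Inequalities for the Bregman divergence

Let $r_i=\langle a_i,x'-x\rangle/\sigma_i(x)$. The $i$-th summand of $D(x',x)$ is $\lambda_i^{-2}(\lambda_ir_i-\log(1+\lambda_ir_i))$, read as $r_i^2/2$ when $\lambda_i=0$. Since $s-\log(1+s)\ge s^2/(2+2|s|)$ for $s>-1$,

$$
D(x',x)\ge\sum_i\frac{r_i^2}{2(1+\lambda_i|r_i|)}\ge\frac{|x'-x|_x-1}2.\tag{19}
$$

The three-point identity and (4) give $D(x,z)\le D(x,y)+D(y,z)+|x-y|_y\,|y-z|_z$. With (19), this yields

$$
1+D(x,z)\le4\big(1+D(x,y)\big)\big(1+D(y,z)\big).\tag{20}
$$

*Proof of (12).* Put $u_i=\langle a_i,\bar x-x\rangle/\sigma_i(x)$. The $i$-th term on the left is $|r_iu_i|/(1+\lambda_ir_i)$, and $J(x,x')=\sum_ir_i^2/(1+\lambda_ir_i)$. The terms with $|u_i|\le t|r_i|$ thus sum to at most $tJ(x,x')$.

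The hypothesis says that $\lambda_i|r_i|/(1+\lambda_ir_i)\le2/t$, and it implies $1+\lambda_ir_i\ge1/3$. Each remaining term is therefore at most

$$
\frac3t\min\Big(u_i^2,\frac{|u_i|}{\lambda_i}\Big)\le\frac6t\cdot\frac{u_i^2}{1+\lambda_i|u_i|}.
$$

By (19), these terms sum to at most $12D(\bar x,x)/t$. ∎

*Proof of (13).* Put $u=x'-x$. On $B_z(20LR)$ we have $D^2\Gamma\preceq4D^2\psi(z)$. Hence

$$
0\le\Gamma(x-tu)\le\Gamma(x)-t\langle\nabla\Gamma(x),u\rangle+2t^2|u|_z^2,\qquad \Gamma(x')\le\Gamma(x)+\langle\nabla\Gamma(x),u\rangle+2|u|_z^2 .
$$

Eliminating the gradient proves the case $F=\Gamma$. For the other case, (3) allows us to use (12). With the three-point identity and (4), it gives

$$
D(\bar x,x')\le(1+12/t)D(\bar x,x)+(1+t)J(x,x').
$$

It remains to note that $J(x,x')\le2|u|_z^2$. ∎

## Appendix B. Proof of Lemma 3

We have $D^2\psi\preceq D^2V\preceq(1+L^{-24})D^2\psi$. By the Brascamp–Lieb inequality [BrL76], $\nu_\theta$ satisfies a Poincaré inequality with constant one in the metric $D^2\psi$. Consequently $\mathbb Ee^{F-\mathbb EF}\le3$ for every $F$ that is $1$-Lipschitz in this metric [BL97, Proposition 4.1].

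Let $F_i=\lambda_i^{-1}\log\sigma_i$ for $i\in I_1$, and $F_i=\langle a_i,\cdot\rangle/\sigma_i$ for $i\in I_0$. In both cases $\nabla F_i=a_i/\sigma_i$, so $F_i$ is $1$-Lipschitz. Since $\sigma_i$ is affine and $x=\mathbb EX$, Jensen's inequality gives $0\le F_i(x)-\mathbb EF_i(X)\le\log3$. Thus $W=\max_i|F_i(X)-F_i(x)|$ satisfies $\mathbb Ee^W\le18n$.

With $\lambda=L^{-12}$, we have

$$
|X-x|_{x,\infty}\le We^{\lambda W},\qquad e^{-2\lambda W}D^2\psi(x)\preceq D^2\psi(X)\preceq e^{2\lambda W}D^2\psi(x).
$$

The tail bound follows from $\mathbb P(W>\ell/2)\le18ne^{-\ell/2}$. Also $\mathbb Ee^{2\lambda W}\le(18n)^{2\lambda}\le1.1$. Hence

$$
\mathbb ED^2V(X)\preceq2D^2\psi(x),\qquad \mathbb E\big[D^2V(X)^{-1}\big]\preceq2D^2\psi(x)^{-1}.
$$

The density decays exponentially at infinity and vanishes to order at least $1/h$ on $\partial\mathcal X$. We may therefore integrate by parts, which gives $\mathbb E(\nabla V-\theta)^{\otimes2}=\mathbb ED^2V$. Finally, the Cramér–Rao and Brascamp–Lieb inequalities give

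$$
(\mathbb ED^2V)^{-1}\preceq\operatorname{Cov}(\nu_\theta)\preceq\mathbb E\big[(D^2V)^{-1}\big].
$$

Inverting proves the bounds on $D^2\Gamma$. ∎

## Appendix C. Proof of Lemma 4

Let $\mu_k$ be the law of $X_k$. As in [AC21], we use the Bregman transport cost $\mathcal D(\varrho,\varrho')=\inf\mathbb ED(Z,Z')$, where the infimum is over couplings of $Z\sim\varrho$ and $Z'\sim\varrho'$.

**A transport inequality.** For $\nu\propto e^{-V}$ with $V$ convex and differentiable on $\mathcal X$, one has [BL00, CE17]

$$
\inf_{Z\sim\varrho,\ X\sim\nu}\mathbb ED_V(Z,X)\le\mathrm{KL}(\varrho\,\|\,\nu).\tag{21}
$$

We recall the argument, which applies on any open convex domain. The costs $c_t(z,x)=[(1-t)V(x)+tV(z)-V((1-t)x+tz)]/t$ increase to $D_V(z,x)$ as $t\downarrow0$. Suppose that bounded functions satisfy $F_1(z)\le F_2(x)+c_t(z,x)$. Apply the Prékopa–Leindler inequality to $e^{-V-tF_2/(1-t)}$, $e^{-V+F_1}$ and $e^{-V}$, and then Jensen's inequality. This gives $\log\int e^{F_1}d\nu\le\int F_2\,d\nu$. Entropy duality and Kantorovich duality, followed by $t\downarrow0$, give (21).

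**Convergence.** Let $\mathsf K_x$ be the law of $U=Y_k/h$ given $X_k=x$. From (2), $\mathbb Ee^{\langle U,u\rangle}=e^{\psi(x+u)-\psi(x)}$. So $(\mathsf K_x)$ is an exponential family with log-partition function $\psi$, and

$$
\mathrm{KL}(\mathsf K_x\,\|\,\mathsf K_{x'})=D(x',x).
$$

Under $\pi(dx)\mathsf K_x(du)$, the conditional law of $x$ given $U$ is the backward law, which we denote by $\nu^U$.

Take any coupling $(X^*,X_k)$ of $\pi$ and $\mu_k$. Given this pair, draw $U\sim\mathsf K_{X_k}$. Convexity of the relative entropy and its chain rule give

$$
\mathbb ED(X^*,X_k)\ge\mathrm{KL}\big(\mathrm{Law}(X^*,U)\,\|\,\pi\otimes\mathsf K\big)=\mathrm{KL}(\mu_k\mathsf K\,\|\,\pi\mathsf K)+\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(X^*\mid U)\,\|\,\nu^U\big).
$$

By data processing, the first term is at least $\mathrm{KL}(\mu_{k+1}\|\pi)$. By (A2), $D_V\ge(1+mh)D$. So (21) and the joint convexity of transport costs [Vil09, Theorem 4.8] bound the second term from below by $(1+mh)\mathcal D(\pi,\mu_{k+1})$. Therefore

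$$
\mathrm{KL}(\mu_{k+1}\|\pi)+(1+mh)\,\mathcal D(\pi,\mu_{k+1})\le\mathcal D(\pi,\mu_k).\tag{22}
$$

For $0<t\le1$, a change of variables gives $\int_{\mathcal X}e^{-f(x_\star+t(x-x_\star))}dx\le t^{-p}\int_{\mathcal X}e^{-f}$. Letting $t\uparrow1$, and then taking $t=1/2$, yields the standard bounds

$$
\mathbb E\langle\nabla f(X^*),X^*-x_\star\rangle\le p,\qquad \mathbb Ee^{(f(X^*)-f(x_\star))/2}\le2^p.\tag{23}
$$

The first bound and (A2) give $\mathbb EJ(X^*,x_\star)\le p/(mh)$. By (20), $\mathcal D_0=\mathbb ED(X^*,x_0)$ is polynomial. By (22), $\mathrm{KL}(\mu_T\|\pi)\le(1+mh)^{1-T}\mathcal D_0$, which is negligible.

**A priori bounds.** For $k\ge1$, (22) gives $\mathrm{KL}(\mu_k\|\pi)\le\mathcal D_0$. Entropy duality and the second bound in (23) then give

$$
mh\,\mathbb ED(X_k,x_\star)\le\mathbb Ef(X_k)-f(x_\star)\le2(\mathcal D_0+p).
$$

For $k=0$, $D(x_0,x_\star)$ is polynomial by assumption. So under a nearly optimal coupling, each of $D(X_k,x_\star)$, $D(x_\star,X^*)$ and $D(X^*,X_k)$ has polynomial expectation.

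By Markov's inequality and (20), $J(X_k,x_\star)$ is polynomial with probability at least $1-N^{-7}$. The same holds for $X_{k+1}$. By Lemma 3, w.h.p. $J(X_{k+1},\bar x)\le2n\ell^2$. Applying (20) along $X_k,x_\star,X_{k+1},\bar x$, in both directions, bounds $J(X_k,\bar x)$. ∎

## Appendix D. Proof of Corollary 2 and verification of the examples

*Proof of Corollary 2.* We use the contraction estimate of [GST26], whose short proof we include. Consider the stationary pair $(X,U)$, a bounded function $F_1(U)$, and $F(x)=\mathbb E[F_1(U)\mid X=x]$. Then $\nabla F(x)=\operatorname{Cov}(F_1(U),U\mid X=x)$. By the Cauchy–Schwarz inequality,

$$
\langle(D^2\psi)^{-1}\nabla F,\nabla F\rangle\le\operatorname{Var}(F_1(U)\mid X=x).
$$

The spectral gap gives $mh\operatorname{Var}F\le\operatorname{Var}F_1-\operatorname{Var}F$. Hence the transition operator of (2) has norm at most $(1+mh)^{-1}$ on centered functions in $L^2(\pi)$. The error of the exact chain after $T$ steps is therefore negligible.

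The law of $(X_k,Y_k)$ is at most $N$ times the stationary law. Under the stationary law, $X_k$ is itself a sample from the backward law given $Y_k$. By Lemma 3 and (3), w.h.p. $\bar x\in B_{X_k}(2\ell)$. Lemmas 3 and 9 use (A2) only through the convexity of $f$, so Lemma 9 applies with $z=X_k$. The coupling of Section 3.5 gives error at most $\varepsilon$, at cost $O(TK^3)$. ∎

**First row.** Here $D^2f$ is obtained from $D^2\phi$ by multiplying each logarithmic term by $\alpha_i/w_i\in[m,1]$. If $\|\zeta-x\|_{x,\infty}<1/2$, then $|s_i(\zeta)/s_i(x)-1|<1/2$. So $f$ extends holomorphically, and each coefficient of the Hessian grows by a factor at most $4$.

**Second row.** The vectors $a_i$ are the coordinate vectors and the $H_j/\sqrt s$. We have $D^2f\succeq I\succeq\frac12D^2\phi$. On the set in (A3), $|\operatorname{Im}H_j^T\zeta|\le\sqrt{s/M}<1$. In this strip the logistic loss is holomorphic, and its second derivative $1/(4\cosh^2(t/2))$ has modulus at most $1$. Hence $\|D^2f(\zeta)\|\le1+s$.

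**Third row.** The function $-\log\det(H^T\mathrm{diag}(x)H)$ is convex, so $m=\alpha$. Write $\zeta_i=x_i(1+r_i)$ with $|r_i|<1/2$. Let the columns of $O$ be an orthonormal basis of the range of $\mathrm{diag}(x)^{1/2}H$, and put

$$
\mathbf Q=O\big(I+O^T\mathrm{diag}(r)O\big)^{-1}O^T .
$$

The inverse exists and $\|\mathbf Q\|\le2$. In the variables $r$, the Hessian of the determinant term is the Hadamard square $\mathbf Q\circ\mathbf Q$. Its norm is at most $\|\mathbf Q\|^2\le4$. The terms $-\alpha\log x_i$ add at most $4\alpha$.
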